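\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bo}{\boldsymbol{\omega}}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Large irrationality exponents in missing digit sets]{The Bugeaud--Durand formula for large irrationality exponents in thin missing digit sets}
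\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bugeaud and Durand predicted that the numbers of irrationality exponent at least $\lambda$ in a missing digit Cantor set $K$ have Hausdorff dimension $\dim(K)/\lambda$ once $\lambda$ is large. The cases of their conjecture known so far concern $\lambda$ close to $2$, where a different formula applies. We prove the prediction for all sufficiently large $\lambda$ when the digits form a long arithmetic progression and the base is large. For these sets we also determine the Hausdorff dimension of Cartesian products of the level sets, and we show that the conjectured phase transition occurs. Behind this is the sharp estimate $Q^{\dim(K)+o(1)}$ for the number of rationals of denominator at most $Q$ within distance $Q^{-\lambda}$ of $K$. The proof rests on a determinant method whose variables are the individual digits.
\end{abstract}

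\maketitle

{\footnotesize
{\em Keywords}: Hausdorff dimension, irrationality exponent, Cantor sets, determinant method\\
Math Subject Classification 2020: 11J83, 11J82, 11H06, 28A80}

\section{Hausdorff dimensions and missing digit sets}

We write $\dim$ for Hausdorff dimension and $\dim_P$ for packing dimension. Only two facts about them are needed. One is the mass distribution principle \cite{falconer}: if a measure gives mass $O(r^s)$ to every ball of radius $r$, then it vanishes on sets of dimension less than $s$. The other is Tricot's inequality \cite{tricot}
\begin{equation}\label{tricot}
\dim(A\times B)\le \dim(A)+\dim_P(B).
\end{equation}

For an integer $b\ge3$ and a set of digits $W\subsetneq\{0,1,\ldots,b-1\}$ with $|W|\ge2$, let
\[
K=C_{b,W}=\Big\{\sum_{j\ge1}a_jb^{-j}: a_j\in W\Big\},\qquad \delta=\dim(K)=\dim_P(K)=\frac{\log|W|}{\log b}.
\]
We study how well the points of $K$ can be approximated by rational numbers, which are not required to lie in $K$.

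\section{Rational approximation on missing digit sets}

The irrationality exponent $\mu(\xi)$ of an irrational number $\xi$ is the supremum of all $\mu$ for which $|\xi-p/q|\le q^{-\mu}$ has infinitely many rational solutions. In the notation of \cite{sch}, put
\[
\W_\lambda=\{\xi:\mu(\xi)=\lambda\},\qquad \W_{\lambda;\infty}=\{\xi:\mu(\xi)\ge\lambda\}.
\]
The study of these sets inside $K$ goes back to a question of Mahler \cite{mahler}. Following work of Levesley, Salp and Velani \cite{lsv}, Bugeaud \cite{bug} showed that every exponent $\lambda\ge2$ occurs in $K$. Schleischitz \cite{sch} proved that
\begin{equation}\label{old}
\dim_P(\W_\lambda\cap K)=\delta,\qquad \dim\big((\W_{\lambda_1}\cap K)\times(\W_{\lambda_2}\cap K)\big)\ge\delta
\end{equation}
for exponents exceeding $(5+\sqrt{17})/2$. As he points out, the Hausdorff dimension of $\W_\lambda\cap K$ is unknown. Bugeaud and Durand \cite{bd} proposed the following answer for the middle third set. It is stated for all missing digit sets in \cite{cvy}.

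\begin{conjecture}[Bugeaud, Durand]\label{conj}
For every $\lambda\ge2$ we have
\[
\dim(\W_{\lambda;\infty}\cap K)=\max\Big\{\delta+\frac2\lambda-1,\ \frac\delta\lambda\Big\}.
\]
\end{conjecture}

The second term is the larger one when $\lambda>(2-\delta)/(1-\delta)$. The classical bounds for the dimension are $\delta/\lambda$ from below and $2\delta/\lambda$ from above \cite{lsv,pv}. Yu \cite{yu} and Chow, Varj\'u and Yu \cite{cvy} confirmed the conjecture for thick sets $K$ and $\lambda$ close to $2$. After the Khintchine theorem of B\'enard, He and Zhang \cite{bhz}, exponents close to the Dirichlet exponent were studied on general self-similar sets by Chen \cite{chen} and by He and Liao \cite{hl1,hl2}. We know of no missing digit set on the line, and no finite $\lambda$, for which the second term has been shown to be the true value.

The problem reduces to counting. Let $N_K(Q,\lambda)$ be the number of rationals of denominator at most $Q$ within distance $Q^{-\lambda}$ of $K$. The lower bounds in the next proposition use alternating blocks of zero digits, as in Erd\H{o}s \cite{erdos} and in \cite{sch}. See Wang and Wu \cite{ww} for a general principle of this kind.

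\begin{proposition}\label{reduce}
Suppose $N_K(Q,\lambda_0)\le Q^{\alpha+o(1)}$ for some $\lambda_0\ge2$. Then
\[
\delta/\lambda\le\dim(\W_{\lambda;\infty}\cap K)\le\alpha/\lambda,\qquad \lambda>\lambda_0.
\]
If $\alpha=\delta$, then for $k\ge1$ and real $\lambda_1,\ldots,\lambda_k>\lambda_0$ we have
\begin{equation}\label{product}
\dim\Big(\prod_{i=1}^k(\W_{\lambda_i}\cap K)\Big)=\Big(k-1+\frac1{\max_i\lambda_i}\Big)\delta.
\end{equation}
\end{proposition}

\begin{proof}
Let $\lambda_0<\lambda'<\lambda$. For $Q$ a power of $2$, consider the intervals of radius $(Q/2)^{-\lambda'}$ around the rationals counted by $N_K(Q,\lambda_0)$. Every point of $\W_{\lambda;\infty}\cap K$ lies in such an interval for infinitely many $Q$. This gives the upper bound $\alpha/\lambda$. Together with \eqref{tricot}, it gives the upper bound in \eqref{product}.

After a rational translation we may assume $0\in W$. Let $\nu_i$ be the law of a number whose digits are independent and uniform in $W$, except that they vanish at the places in $(j!,\lambda_ij!]$ for all large $j\equiv i\bmod k$. Then $\nu_i$ is carried by $\W_{\lambda_i;\infty}\cap K$. Among the first $m$ digits at least $(1/\lambda_i-o(1))m$ are free, so $\nu_i$ vanishes on sets of dimension less than $\delta/\lambda_i$. This proves the first lower bound. If $\alpha=\delta$, it also shows that $\nu_i(\W_{\lambda;\infty})=0$ for $\lambda>\lambda_i$, so $\nu_i$ is carried by $\W_{\lambda_i}$. The $k$ factors together have at least $(k-1+1/\max_i\lambda_i-o(1))m$ free digits among their first $m$ places. The mass distribution principle for $\prod\nu_i$ now gives \eqref{product}.
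\end{proof}

The Fourier method of \cite{yu,cvy} estimates $N_K(Q,\lambda)$ with an error of at least one for each denominator. For large $\lambda$ the expected total $Q^\delta$ is much smaller than the number of denominators, so another method is needed.

\section{Large irrationality exponents in thin missing digit sets}

\subsection{Main new results}\label{main}

\begin{theorem}\label{A}
There is an absolute constant $M_0$, and for each $M\ge M_0$ a number $b_0(M)$, with the following property. Let $b\ge b_0(M)$, let the digit set $W$ be an arithmetic progression with $M$ terms, and let $K=C_{b,W}$. Then there is $\lambda_0=\lambda_0(K)$ such that
\[
\dim(\W_\lambda\cap K)=\dim(\W_{\lambda;\infty}\cap K)=\frac{\dim(K)}{\lambda},\qquad \lambda>\lambda_0.
\]
Thus Conjecture~\ref{conj} holds for $K$ and all large $\lambda$. Moreover, \eqref{product} holds for all $k\ge1$ and all real $\lambda_1,\ldots,\lambda_k>\lambda_0$.
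\end{theorem}

For these sets and exponents, the inequality in \eqref{old} is thereby replaced by an exact formula, for any number of factors. The change of regime in Conjecture~\ref{conj} follows as well.

\begin{corollary}
For $K$ as in Theorem~\ref{A}, the function $\lambda\mapsto\dim(\W_{\lambda;\infty}\cap K)$ is not real analytic on $(2,\infty)$.
\end{corollary}

\begin{proof}
Otherwise it would equal $\delta/\lambda$ throughout. But by Chen \cite{chen}, the points of $K$ with exponent greater than $2$ form a set of dimension $\delta$, so the function tends to $\delta$ as $\lambda\to2$.
\end{proof}

By Proposition~\ref{reduce}, Theorem~\ref{A} follows from the next result.

\begin{theorem}\label{count}
For $K$ as in Theorem~\ref{A} there is $\lambda_0$ with $N_K(Q,\lambda_0)=Q^{\delta+o(1)}$.
\end{theorem}

Our constants are very large. The argument loses a constant factor for each digit, which is why $M$ must be large. In particular the following remains open.

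\begin{problem}
Does Theorem~\ref{A} hold for the middle third set? Can one take $\lambda_0=(2-\delta)/(1-\delta)$?
\end{problem}

\subsection{Generalisations}\label{gen}

For digit sets with no additive structure, we can replace the factor $2$ between the classical bounds by $1+\epsilon$. Here $\lambda_0$ does not depend on $K$.

\begin{theorem}\label{general}
For every $\epsilon>0$ there are $\lambda_0,M_1,A$ with the following property. If $M\ge M_1$, $b\ge M^A$, and $W\subseteq\{0,\ldots,M-1\}$ satisfies $|W|\ge M^\epsilon$, then
\[
\frac\delta\lambda\le\dim(\W_{\lambda;\infty}\cap C_{b,W})\le(1+\epsilon)\frac\delta\lambda,\qquad\lambda>\lambda_0.
\]
\end{theorem}

We outline the proofs. Let $Q=b^n$. A rational $s$ very close to a thin set $K$ has small fractional parts $b^js$ for $j\le vn$, where $v$ is large. Pisot's classical argument \cite{salem} would show that Hankel determinants of these numbers vanish. It loses a factor $\sqrt n$ in each row, so it fails for fixed $b$.

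In \S~\ref{aux} we use all polynomials of degree $O(n)$ in the digits instead. We show that the digit strings split into few classes, each of which behaves like a subset of a variety of dimension $(1+\epsilon)n$. This step adapts the determinant method of Bombieri and Pila \cite{bp} and Heath-Brown \cite{hb} to a growing number of variables. In \S~\ref{exact} we remove the $\epsilon$ by passing to sumsets. We show that a counterexample to Theorem~\ref{count} would contain very many rationals with a single denominator, and that this forces nearly periodic expansions, which can be counted.

\section{Auxiliary polynomials in the digits}\label{aux}

\subsection{Digits}
Write $\den(s)$ for the denominator of $s\in\Q/\Z$.

\begin{definition}
For $s\in\Q/\Z$ let $x_j=x_j(s)\in[-1/2,1/2)$ represent $b^js$. The integers $\omega_j=bx_{j-1}-x_j$ are the \emph{digits} of $s$. For an integer $M<b/2$ put
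\[
\B(n,N,M)=\{s\in\Q/\Z:\ \den(s)\le b^n,\ |x_j(s)|\le M/b\text{ for }0\le j\le N\}.
\]
\end{definition}

On this set $|\omega_j|\le M$ for $j\le N$, and
\begin{equation}\label{expansion}
x_0=\sum_{j\le L}\omega_jb^{-j}+b^{-L}x_L,\qquad L\le N.
\end{equation}
So two elements with the same first $L$ digits are at distance less than $b^{-L}$. In particular, an element is determined by its first $2n$ digits. We shall add a bounded number of elements, with $b$ so large that the $x_j$, and hence the digits, simply add up.

The aim of this section is the following estimate.

\begin{proposition}\label{core}
For every $\epsilon>0$ there is an integer $v$ such that the following holds if $M$ and $\log b/\log M$ are large in terms of $\epsilon$, and $n$ is large. Let $\Omega$ be the set of vectors $(\omega_1,\ldots,\omega_{4n})$ arising from $\B(n,vn,M)$. Then for every prime $p$ and every finite $W\subseteq\Z$,
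\[
|\Omega\bmod p|\le M^{\epsilon n}p^{(1+\epsilon)n},\qquad |\Omega\cap W^{4n}|\le M^{\epsilon n}|W|^{(1+\epsilon)n}.
\]
\end{proposition}

A standard argument turns polynomial relations into bounds of this form.

\begin{lemma}\label{foot}
Let $W$ be a finite subset of a field and $\Omega\subseteq W^L$. Suppose that for every choice of $r$ variables, some non-zero polynomial in these variables, of degree less than $D$ in each, vanishes on $\Omega$. Then $|\Omega|\le(2D)^L|W|^r$.
\end{lemma}

\begin{proof}
Fix a monomial order. The functions on $\Omega$ are spanned by the monomials not divisible by the leading monomial of any polynomial vanishing on $\Omega$. In such a monomial all exponents are less than $|W|$, and fewer than $r$ of them are at least $D$.
\end{proof}

A relation over $\Z$ may be taken primitive, so it also gives a relation modulo every prime.

\subsection{An inequality for lattices of polynomials}
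Let $v\ge10$ and $N=vn$. Fix a non-empty $X\subseteq\B(n,N,M)$ and $m\in\{0,n\}$. Consider the algebra of functions
\[
X\longrightarrow\R[e_0,\ldots,e_N]/(e_0,\ldots,e_N)^{m+1}.
\]
We give it the Euclidean norm for which the functions $b^{|\alpha|}e^\alpha\mathbf 1_{\{s\}}$ are orthonormal. Put
\[
\bx_j=x_j+e_j,\qquad\bo_j=b\bx_{j-1}-\bx_j,\qquad\bs=\bx_0,\qquad\bt_L=\sum_{j\le L}b^{-j}\bo_j.
\]
As in \eqref{expansion}, we have $\bs-\bt_L=b^{-L}\bx_L$. Multiplication by $\bx_j$ has norm at most $(M+1)/b$, and multiplication by $\bo_j$ has norm at most $M+2$.

All degrees below are $O_v(n)$. The letter $E$ denotes non-negative quantities of size $O_v(n\log M/\log b)$, not always the same. We take $\log b/\log M$ so large that $E/n$ is as small as required, and in particular $E\le n$. Since $|X|\le(2M+1)^{2n}$, a monomial in $\bs,\bo_1,\ldots,\bo_N$ has norm at most $b^E$. There are at most $b^E$ such monomials.

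Finitely many of these monomials generate a lattice, because their coordinates are rational. For a lattice $\Lambda$ put $f(\Lambda)=\log_b\det\Lambda$. We use two facts.

\begin{itemize}
\item[(F1)] If $\Lambda$ consists of integer polynomials in $\bs$ and the $\bo_j$, of degree at most $J$ in $\bs$, then $f(\Lambda)\ge-(Jn+m)\rk\Lambda$.
\item[(F2)] If $\Lambda'$ is generated by $\Lambda$ and by vectors within distance $b^y$ of the span $\R\Lambda$, then $f(\Lambda')\le f(\Lambda)+y(\rk\Lambda'-\rk\Lambda)$.
\end{itemize}

For (F1), note that $\Lambda$ lies in the lattice with orthogonal basis $\den(s)^{-J}e^\alpha\mathbf 1_{\{s\}}$, and apply the Cauchy--Binet formula. Fact (F2) follows from Hadamard's inequality.

\begin{lemma}\label{key}
Let $L\le N$. Let $V_0,\ldots,V_k$ be lattices generated by monomials in $\bs$ and the $\bo_j$, of degree at most $J$ in $\bs$, such that $\bo_jV_i\subseteq V_{i+1}$ for $j\le L$. Put
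\[
V_i^+=V_{i+1}+\bs V_i,\qquad g_i=\rk V_i^+-\rk V_{i+1},\qquad\sigma_i=f(V_{i+1})-f(V_i^+).
\]
Let $h$ be the dimension spanned by the products of $V_0$ with the monomials of degree $k$ in $\bx_0,\ldots,\bx_L$. Then
\[
(k-Jn-m-E)h\le\sum_{i=1}^k\big(\sigma_{k-i}+(k+Li+E)g_{k-i}\big).
\]
\end{lemma}

\begin{proof}
Choose $h$ independent products of a monomial generator of $V_0$ with a monomial of degree $k$ in $\bx_0,\ldots,\bx_L$. Each has norm at most $b^{E-k}$. For $c\in\Z^h$, form their linear combination with coefficients $c$, and replace every factor $\bx_j$ by
\[
\bx_j+b^j(Y-\bs)=b^jY-\sum_{i\le j}b^{j-i}\bo_i .
\]
This gives a polynomial $\Phi(Y)=\sum_iR_iY^i$ with $R_i\in V_{k-i}$, and $\Phi(\bs)$ is the original combination. Put $H_i=\sum_{l\ge i}\bs^{l-i}R_l$, so that $H_0=\Phi(\bs)$.

Let $G_i$ be the group of $c$ for which $H_l\in V_{k-l}$ for all $l\ge i$. Then $G_k=\Z^h$. Since $H_{i-1}=R_{i-1}+\bs H_i$, the map $c\mapsto H_{i-1}$ embeds $G_i/G_{i-1}$ into $V_{k-i}^+/V_{k-i+1}$.

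Let $c\in G_i$ have entries of size at most $b^k$. We claim that $H_{i-1}$ lies within $b^{k+Li+E}$ of $\R V_{k-i+1}$. Substitute $Y=\bt_L+b^{-L}Z$ in the identity
\[
\sum_lH_lY^l=\Phi(\bs)+Y\,\frac{\Phi(Y)-\Phi(\bs)}{Y-\bs}.
\]
Then $Y-\bs=b^{-L}(Z-\bx_L)$, and the factors above become $\bx_j+b^{j-L}(Z-\bx_L)$. Hence the right hand side is a polynomial in $Z$ whose coefficients have norm at most $b^{k+L+E}$. On the left, the coefficient of $Z^{i-1}$ is
\[
b^{-L(i-1)}\Big(H_{i-1}+\sum_{l\ge i}\binom l{i-1}\bt_L^{\,l-i+1}H_l\Big).
\]
The sum lies in $\R V_{k-i+1}$, which proves the claim.

Let $\Lambda$ be the projection of $V_{k-i}^+$ orthogonally to $V_{k-i+1}$. It has rank $g_{k-i}$ and covering radius at most $b^E$. By comparing volumes, it has at most $b^{(k+Li+E)g_{k-i}}/\det\Lambda$ points in the ball allowed by the claim. The torsion subgroup of $V_{k-i}^+/V_{k-i+1}$ has order $b^{\sigma_{k-i}}\det\Lambda$. So inside any coset of $G_i$, the box $[0,b^k]^h$ meets at most $b^{\sigma_{k-i}+(k+Li+E)g_{k-i}}$ cosets of $G_{i-1}$. The product of these numbers bounds the number of cosets of $G_0$ that meet the box.

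On the other hand, if $0\ne c\in G_0$, then $\Phi(\bs)$ is a non-zero element of $V_k$. By (F1) its norm is at least $b^{-Jn-m}$, so $c$ has an entry of size at least $b^{k-Jn-m-E}$. Hence the box meets at least $b^{(k-Jn-m-E)h}$ cosets of $G_0$.
\end{proof}

\subsection{Relations of high multiplicity}
A first application of Lemma~\ref{key} gives relations in a number of variables that does not depend on $v$.

\begin{lemma}\label{mult}
Let $D=2^v$ and let $\log b/\log M$ be large in terms of $v$. For every $S\subseteq\{1,\ldots,N\}$ with $|S|=200n$ there is a non-zero integer polynomial $F_S$ in the variables indexed by $S$, of degree less than $D$ in each and with coefficients $M^{O_v(n)}$, which has multiplicity at least $n$ at the digit vector of every element of $\B(n,N,M)$.
\end{lemma}

\begin{proof}
Take $X=\B(n,N,M)$ and $m=n$. Let $T_{k,J}$ be generated by the monomials of degree $k$ in $\bs,\bo_1,\ldots,\bo_N$ whose degree in $\bs$ is at most $J$. Put $u_k=\rk T_{k,k}$. This is also the dimension spanned by the monomials of degree $k$ in the $\bx_j$. Choose $k\le200Dn$ maximising $u_k(1+k/n)^{-100n}$. We show that $k<100n$.

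Suppose not, and put $J_0=\lfloor k/(8n)\rfloor\ge k/(9n)$. Apply Lemma~\ref{key} with $L=N$ and $V_i=T_{i,J}$, and denote the resulting numbers by $g_{i,J}$ and $\sigma_{i,J}$. Here $V_i^+=T_{i+1,J+1}$. Modulo $\R T_{i+1,J}$, a new generator $\bs^{J+1}\bo^\alpha$ equals $(\bs-\bt_N)^{J+1}\bo^\alpha$, which has norm at most $b^{E-N(J+1)}$. So (F2) gives $\sigma_{i,J}\ge NJg_{i,J}\ge0$. By (F1) and (F2),
\[
\sum_{0\le J<2J_0}\sigma_{i,J}=f(T_{i+1,0})-f(T_{i+1,2J_0})\le(E+2J_0n+n)u_{i+1}\le3J_0nu_{i+1}.
\]
Averaging Lemma~\ref{key} over $J_0\le J<2J_0$, we obtain
\[
\frac k2\,u_k\le3n\sum_{i=1}^ku_{k-i+1}\Big(1+\frac{k+Ni+n}{NJ_0}\Big)\le3n\sum_{i=1}^ku_{k-i+1}\Big(2+\frac{9ni}k\Big).
\]
By the choice of $k$ we have $u_{k-i+1}\le u_ke^{-(i-1)a}$ with $a=100n/(k+n)$. Now $\sum_{i\ge1}e^{-(i-1)a}\le1+1/a\le0.021k/n$, and $\sum_{i\ge1}ie^{-(i-1)a}$ is the square of this sum. So the right hand side is less than $0.14ku_k$, a contradiction.

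Since $u_k\le2^{N+k}$, it follows that $u_l\le2^{N+100n}(201D)^{100n}$ for all $l\le200Dn$. A polynomial $F$ satisfies $F(\bo_1,\ldots,\bo_N)=0$ if and only if its Taylor coefficients of order at most $n$ vanish at all digit vectors. For the $D^{200n}$ coefficients of $F_S$, these linear conditions have rank at most $\sum_{l\le 200Dn}u_l\le D^{200n}/2$. They have integer coefficients of size $M^{O_v(n)}$. Siegel's lemma completes the proof.
\end{proof}

\subsection{Splitting into cells}
The essential point of the next lemma is that $C_1$ does not depend on $v$.

\begin{lemma}\label{cells}
For every $\epsilon_1>0$ there is $C_1$ with the following property. Let $v\ge10$, let $M$ and $\log b/\log M$ be large in terms of $v$ and $\epsilon_1$, and let $n$ be large. Then $\B(n,N,M)$ splits into at most $M^{201\epsilon_1n}$ cells, on each of which the polynomials of degree at most $k$ in $\omega_1,\ldots,\omega_N$ span a space of dimension at most $e^{C_1(k+n)}$, for every $k$.
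\end{lemma}

\begin{proof}
Identify elements with their digit vectors in $\Z^N$. Let $\theta>0$ be small in terms of $v$.

\underline{Construction of the cells}. Given a point $a$, we define disjoint sets of indices $B_1,B_2,\ldots$ as follows. As long as at least $200n$ indices lie outside $B_1\cup\cdots\cup B_{i-1}$, let $S$ consist of the first $200n$ of them. Let $F_i=F_S$ be given by Lemma~\ref{mult}, and let $m_i\ge n$ be its multiplicity at $a$. Among the monomials $y^\beta$ occurring in $F_i(a+y)$, choose $y^{\beta_i}$ minimising $|\beta|+\theta|\supp\beta|$, and put $B_i=\supp\beta_i$. Then
\begin{equation}\label{beta}
|\beta_i|\le m_i+\theta N,\qquad|B_i|\ge n/D.
\end{equation}
The process stops after $I\le vD$ steps. The remaining indices form a set $B_{I+1}$ of size less than $200n$.

The product of the coefficients of the $y^{\beta_i}$ is a non-zero integer of size $M^{O_v(n)}$. It has $O_{v,\epsilon_1}(n)$ prime factors in $[M^{\epsilon_1},2M^{\epsilon_1}]$, counted with multiplicity. As $M$ is large, some prime $p>D$ in this interval divides it at most $\theta^2n$ times. Attach such a prime to $a$.

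Two points are in the same cell if they have the same $B_i$, $m_i$ and $p$, and are congruent modulo $p$. By Lemmas~\ref{foot} and~\ref{mult}, the number of cells is at most $e^{O_v(n)}M^{200\epsilon_1n}\le M^{201\epsilon_1n}$.

\underline{Leading terms}. Fix a cell and a point $a$ in it. Write its points as $a+y$ with $y\in p\Z^N$. Put
\[
w_j=\frac14+\frac{i}{8(vD+1)},\qquad j\in B_i,
\]
and give a term $cy^\gamma$ with $c\in\Q$ the weight $\ord_p(c)+w\cdot\gamma$. We break ties by a tiny generic perturbation of $w$. Let $\gamma_i$ be the exponent of the term of least weight in $F_i(a+y)$. By the choice of $p$, for the unperturbed $w$ we have
\[
w\cdot\gamma_i\le w\cdot\beta_i+\theta^2n.
\]
Among the variables of $F_i$, those in $B_i$ have the least weight, by a margin depending only on $v$. Hence $|\gamma_i|\le|\beta_i|+4\theta^2n$. Moreover, by \eqref{beta} and $|\gamma_i|\ge m_i$, the part of $\gamma_i$ outside $B_i$ has degree $O_v(\theta n)$. The minimality of $\beta_i$ gives $|\supp\gamma_i|\ge|B_i|-4\theta n$. Therefore
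\begin{equation}\label{cover}
|B_i\setminus\supp\gamma_i|=O_v(\theta n),\qquad r_i:=|\gamma_i|-m_i+1=O_v(\theta n).
\end{equation}

Let $Z\subseteq\supp\gamma_i$ have $r_i$ elements. The derivative $\partial^{\gamma_i-\mathbf 1_Z}F_i$ has order $m_i-1$, so it vanishes on the cell. All exponents in $F_i$ are less than $p$, so the term of least weight in this derivative is a constant multiple of $\prod_{j\in Z}y_j$. Call a monomial \emph{standard} if it is divisible by none of these products. By \eqref{cover}, a standard monomial involves $O_v(\theta n)$ variables outside $B_{I+1}$. For small $\theta$, the number of standard monomials of degree at most $t$ is therefore at most
\begin{equation}\label{standard}
2^n\cdot2^{201n+t}.
\end{equation}

\underline{The determinant}. On the cell, a non-standard term can be replaced by terms whose weights are larger by at least a fixed positive amount. Start from a polynomial in $\Z[y]$ and repeat this until all non-standard terms have weight at least $t$. All weights remain non-negative. Since $w_j\le1/2$, the values of a term $cy^\gamma$ on the cell have $p$-adic order at least its weight plus $|\gamma|/2$. So on the cell, every integer polynomial is a linear combination of standard monomials of degree at most $t$, plus a function whose values have $p$-adic order at least $t/2$.

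We may assume $k\ge n$. Let $h$ be the dimension in question, so that $h\le2^{N+k}\le M^k$. There are $h$ monomials in the digits and $h$ points of the cell whose evaluation matrix has a non-zero determinant, of size at most $(hM^k)^h\le M^{2kh}$. Take $t=\lfloor8k/\epsilon_1\rfloor+1$, and suppose that \eqref{standard} is at most $h/2$. Then the matrix is the sum of a $p$-integral matrix of rank at most $h/2$ and a matrix with entries of order at least $t/2$. Its determinant is thus at least $p^{th/4}>M^{2kh}$ in absolute value. This contradiction gives $h\le2^{202n+t+1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{core}}
It suffices to treat $\epsilon<1/10$ and to obtain the bounds with $4\epsilon$ in place of $\epsilon$. Let $C_1$ be given by Lemma~\ref{cells} for $\epsilon_1=\epsilon/201$. Let $G$ be an even integer, large in terms of $C_1$ and $\epsilon$, and put $\ell=G^3$ and $d=(1+\epsilon)n$. Take an integer $I\ge2\ell^2C_1(G+1)$, and put $L_i=4\ell^in$ and $v=4\ell^I$. We let $X$ be a cell and take $m=0$.

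\underline{Choice of the parameters}. Let $\Psi_i$ be the maximum, over $k\le Gn$, of $(1+k/n)^{-d}$ times the dimension spanned by the monomials of degree $k$ in the first $L_i$ digits. Then $1\le\Psi_0\le\cdots\le\Psi_I\le e^{C_1(G+1)n}$. So there is $i<I$ with $\Psi_{i+1}\le e^{n/(2\ell^2)}\Psi_i$. Put $L=L_i$.

Let $U_{k,l}$ be generated by the monomials of degree $k$ in $\bo_1,\ldots,\bo_{\ell L}$ with at most $l$ factors of index greater than $L$. Let $h_{k,l}$ be its rank. Choose $k_0\le Gn$ and $l_0\ge0$ maximising
\[
h_{k,l}\,(1+k/n)^{-d}e^{-l/\ell^2}.
\]
The maximum lies between $\Psi_i$ and $\Psi_{i+1}e^{-l_0/\ell^2}$, so $l_0\le n/2$. Put $l_1=l_0+\ell\le n$ and $h=h_{k_0,l_0}$.

\underline{Multiplication by $\bs$ adds little rank}. Fix $k$ for the moment, and put
\[
P_l=U_{k+1,l}+\bs U_{k,l-1},\qquad P_l'=U_{k+1,l}+\bs U_{k,l},\qquad g_{k,l}=\rk P_l'-h_{k+1,l},
\]
where $U_{k,-1}=0$. We have $\bt_LU_{k,l}\subseteq\R U_{k+1,l}$ and $\bt_{\ell L}U_{k,l-1}\subseteq\R U_{k+1,l}$. So the generators of $\bs U_{k,l}$ lie within $b^{E-L}$ of $\R U_{k+1,l}$, and those of $\bs U_{k,l-1}$ lie within $b^{E-\ell L}$ of it.

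Comparing (F1) with (F2) for $P_l'$ gives $Lg_{k,l}\le2n\rk P_l'$, and hence $\rk P_l'\le2h_{k+1,l}$. We make the same comparison for $P_l$, and along the chain $P_0\subseteq P_0'\subseteq P_1\subseteq\cdots\subseteq P'_{l_1}$. This gives
\[
\ell L(\rk P_l-h_{k+1,l})\le4nh_{k+1,l},\qquad L\sum_{l\le l_1}(\rk P_l'-\rk P_l)\le4nh_{k+1,l_1}.
\]
Therefore
\begin{equation}\label{gbar}
\frac1\ell\sum_{l_0<l\le l_1}g_{k,l}\le\frac{8n}{\ell L}\,h_{k+1,l_1}.
\end{equation}

\underline{Conclusion}. We show that $k_0=O(n/\epsilon)$ with an absolute constant. We may assume $k_0>n$ and $E\le n/G$. For $l_0<l\le l_1$, apply Lemma~\ref{key} to $V_j=U_{l+j,l}$ for $0\le j\le k_0-l$, with $J=0$. Bounding the numbers $\sigma_j$ by (F1) and (F2), we get
\[
(k_0-2n)h\le\sum_{j=1}^{k_0}\big((n+E)h_{k_0-j+1,l}+(k_0+Lj+2n)g_{k_0-j,l}\big).
\]
By maximality, $h_{k_0-j+1,l_1}\le he^{1/\ell}e^{-(j-1)a}$ with $a=d/(k_0+n)$. Put $\Sigma=\sum_{j\ge1}e^{-(j-1)a}$, so that $\Sigma\le2+k_0/d\le G+2$. We average over $l$ and use \eqref{gbar} together with $k_0+Lj+2n\le GLj$. The result is
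\[
k_0-2n\le e^{1/\ell}\Big((n+E)\Sigma+\frac{8nG}\ell\Sigma^2\Big)\le\frac{k_0}{1+\epsilon}+O(n).
\]
Hence $k_0=O(n/\epsilon)$.

By maximality and Lemma~\ref{cells}, we now have $h_{k,0}\le e^{O(C_1n/\epsilon)}(1+G)^d$ for all $k\le Gn$. As $G$ is large, the polynomials of degree at most $Gn$ in $\omega_1,\ldots,\omega_{4n}$ span a space of dimension at most $G^{(1+2\epsilon)n}$ on the cell. This is less than $(G/2)^r$, where $r=\lceil(1+3\epsilon)n\rceil\le2n$. So any $r$ of these digits satisfy a non-trivial integer relation of degree less than $G/2$ in each variable. By Lemma~\ref{foot}, the cell contributes at most $G^{4n}p^r$ residues modulo $p$, and at most $G^{4n}|W|^r$ points of $W^{4n}$. There are at most $M^{\epsilon n}$ cells, and the proposition follows. \qed

\section{Proofs of results in \S~\ref{main}}\label{exact}

It remains to prove Theorem~\ref{count}. From now on $o(\cdot)$ refers to $n\to\infty$ with all other parameters fixed. We often use that a non-zero integer of size $b^{O(n)}$ has $e^{o(n)}$ divisors.

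\subsection{Sumsets and the number of denominators}
Every $z\in\Q/\Z$ is a sum of components of prime power order. Comparing orders at each prime gives the following fact.

\begin{itemize}
\item[(F3)] If $z=y\pm y'$, then $y=z'+y''$, where $z'$ is a sum of some components of $z$ and $\den(y'')$ divides $\gcd(\den y,\den y')$.
\end{itemize}

Indeed, take for $z'$ the components at the primes that divide $\den y$ more often than $\den y'$. The next lemma uses the familiar passage to a spread subfamily, as in \cite{alwz}.

\begin{lemma}\label{spread}
Fix $\kappa>0$ and $t\ge2$. Let $X\subseteq\Q/\Z$ be non-empty, with denominators at most $b^n$. There are a positive integer $q_0$ and a set $Y\subseteq X$ with $|Y|\ge b^{-\kappa n}|X|$, all of whose denominators are divisible by $q_0$, such that independent uniform $s_1,\ldots,s_t\in Y$ satisfy the following.
\begin{itemize}
\item[(i)] For every $d$, the probability that $d\mid\den(q_0s_i)$ is at most $d^{-\kappa}$.
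\item[(ii)] On an event of probability $1-o(1)$, the value of $s_1\pm\cdots\pm s_t$ determines the tuple $(q_0s_1,\ldots,q_0s_t)$ up to $e^{o(n)}$ possibilities.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X(d)=\{s\in X:d\mid\den s\}$. Choose $q_0$ maximising $q_0^\kappa|X(q_0)|$ and put $Y=X(q_0)$. This gives the size of $Y$ and (i). Let $g_i$ be the greatest common divisor of $\den(q_0s_i)$ and $\prod_{j\ne i}\den(q_0s_j)$. By (i) and the divisor bound, all $g_i$ are $e^{o(n)}$ with probability $1-o(1)$. Now (ii) follows from (F3) with $y=q_0s_i$.
\end{proof}

Proposition~\ref{core} bounds the number of points by roughly $M^n$. For the number of denominators we can save a power.

\begin{proposition}\label{denoms}
There is an absolute constant $v$ such that, if $M$, $\log b/\log M$ and $n$ are large, the elements of $\B(n,vn,M)$ have at most $M^{0.995n}$ different denominators.
\end{proposition}

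\begin{proof}
We use Proposition~\ref{core} with $\epsilon=10^{-4}$, and we double its $v$. Suppose $X\subseteq\B(n,vn,M)$ has more than $M^{0.995n}$ elements, with distinct denominators. Choose a prime $p\in[M^{0.95},2M^{0.95}]$, and split $X$ into classes according to the first $4n$ digits modulo $p$. There are at most $M^{0.9503n}$ classes.

A difference of two elements of one class is determined by its first $4n$ digits, which are multiples of $p$ in $[-2M,2M]$. So there are at most $M^{0.21n}$ such differences in total. Call $s\in X$ bad if its class contains $s'\ne s$ with $\gcd(\den s,\den s')\le b^{0.3n}$. By (F3), the bad elements lie in $M^{0.21n}e^{o(n)}$ translates of the set of fractions with denominator at most $b^{0.3n}$. Each translate is $b^{-0.6n}$-separated, so it contains at most $(2M+1)^{0.6n+1}$ elements of $X$. Thus fewer than half of the elements are bad.

Hence some class contains a set $X'$ of at least $M^{0.0446n}$ elements that are not bad. Since the denominators are distinct, $s\mapsto q_0s$ is injective in Lemma~\ref{spread}. That lemma, with $t=2$ and $b^\kappa=e$, gives
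\[
|X'-X'|\ge|X'|^2e^{-3n}\ge M^{0.089n}.
\]
On the other hand, the elements of $X'-X'$ have denominators at most $b^{n_1}$, where $n_1=\lceil1.7n\rceil$. They are determined by their first $2n_1$ digits. These are multiples of $p$, so they are determined by their residues modulo a prime $p'\in[5M^{0.05},10M^{0.05}]$. Proposition~\ref{core} gives
\[
|X'-X'|\le(2M)^{\epsilon n_1}(p')^{(1+\epsilon)n_1}\le M^{0.086n},
\]
a contradiction.
\end{proof}

\subsection{Rationals with a given denominator}
We quote two theorems. A lattice is \emph{stable} if it has determinant $1$ and all its sublattices have determinant at least $1$. Regev and Stephens-Davidowitz \cite[\S~6]{rs} deduced the first statement from the slicing conjecture, which was proved by Klartag and Lehec \cite{kl}. The second is \cite[Theorem~1.3]{ggmt}. All implied constants are absolute.

\begin{theorem}[Regev, Stephens-Davidowitz; Klartag, Lehec]\label{covering}
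A stable lattice of rank $k$ has covering radius $O(\sqrt k)$.
\end{theorem}

\begin{theorem}[Gowers, Green, Manners, Tao]\label{pfr}
If a finite set $A\subseteq\Z^k$ satisfies $|A+A|\le T|A|$, then some affine subspace of dimension $O(\log T)$ contains at least $T^{-O(1)}|A|$ points of $A$.
\end{theorem}

\begin{lemma}\label{ball}
Let $\Lambda$ have rank $k\le r$, and suppose $\det\Lambda'\ge\tau^{\rk\Lambda'}$ for all sublattices $\Lambda'$. Then every ball of radius $\tau\sqrt r$ contains at most $(Cr/k)^{k/2}$ points of $\Lambda$, with $C$ absolute.
\end{lemma}

\begin{proof}
Let $\tau=1$. The successive quotients in the canonical filtration of $\Lambda$ (see \cite{rs}) are stable lattices dilated by factors at least $1$. Take the orthogonal product of the Voronoi cells of these stable lattices. It has volume $1$, its translates by $\Lambda$ do not overlap, and by Theorem~\ref{covering} it has radius $O(\sqrt k)$. Now compare volumes.
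\end{proof}

We also need that few polynomials have Mahler measure $\mathcal M(R)$ close to $1$. Counting polynomials through the power sums of their roots is an idea of Dubickas and Konyagin \cite{dk}.

\begin{lemma}\label{mahler}
For every $\epsilon>0$ there is $\eta>0$ such that, for large $d$, at most $e^{\epsilon d}$ integer polynomials $R$ of degree at most $d$ satisfy $\mathcal M(R)\le e^\eta$.
\end{lemma}

\begin{proof}
Let $\eta$ be small. We may fix the degree and assume that $R$ is monic with $R(0)=\pm1$. Define the level of a root $\alpha$ as $\lfloor d\,|\log|\alpha||\rfloor$. The levels sum to at most $2\eta d$. We record data that determine each power sum $S_k=\sum\alpha^k$, $k\le d$, up to $O(\eta k)$. By Newton's identities, $S_1,\ldots,S_{k-1}$ determine $S_k$ modulo $k$. So these data determine $R$.

For $j\ge1$, split the numbers of level $j$ into $O(de^{2j})$ regions on which $\log\alpha$ varies by at most $e^{-j}/d$. Then $\alpha^k$ varies by $O(k/d)$ on a region. Recording the number of roots in each region therefore fixes the contribution of the positive levels up to $O(\eta k)$. The number of possible records is at most
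\[
\eta^{-2\eta d}\prod_{j\ge1}(1-\eta^j)^{-O(de^{2j})}=\exp\big(O(d\eta\log(1/\eta))\big).
\]

Split level $0$ by a grid of mesh about $\eta/d$ in $\log\alpha$. Record the regions with more than $\sqrt d$ roots and the numbers of roots in them. This has $e^{o(d)}$ outcomes and fixes their contribution up to $O(\eta k)$. The contribution $S_k'$ of the remaining roots satisfies
\[
\sum_{k\le d}|S_k'|^2\ll\sum_{\alpha,\alpha'}\min\{d,|1-\alpha\overline{\alpha'}|^{-1}\}\ll_\eta d^{5/2}\log d.
\]
So $|S_k'|\le\eta k$ for all but $O(d^{0.9})$ values of $k$. We record these $k$, and the corresponding $S'_k=O(d)$ to precision $\eta$, in $e^{o(d)}$ ways.
\end{proof}

\begin{proposition}\label{fixed}
Let $M$ be large, $0<\eta\le1/2$, and $N=vn$ with $v\ge10$ even. Let $b$ be large in terms of $M,\eta,v$, and let $n$ be large. Write $\B_q$ for the set of elements of $\B(n,N,M)$ with denominator $q$.
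\begin{itemize}
\item[(a)] For each $q$ there are a subspace $V\subseteq\R^{2n}$ of dimension at most $(1+2\eta)n$ and a partition of $\B_q$ into at most $e^{\eta n}$ parts with the following property. For each part and each $0\le J\le N/2$, the vectors $(\omega_{J+1},\ldots,\omega_{J+2n})$ lie in one translate of $V$.
\item[(b)] If $v$ is large in terms of $M$ and $\eta$, there is a set $\mathscr Q$ of at most $e^{\eta n}$ integers, each at least $b^{n/3000}$, such that every $q$ with $|\B_q|\ge M^{n/1000}$ has a divisor in $\mathscr Q$.
\end{itemize}
\end{proposition}

\begin{proof}
For $s\in\B_q$, the vector $x(s)=(x_0,\ldots,x_N)$ has length at most $\rho=M\sqrt{N+1}/b$ and lies in the lattice
\[
\mathcal L=\Z^{N+1}+\Z\,q^{-1}(1,b,\ldots,b^N).
\]
Put $\ell=N/2$ and $\pi_j(y)=(y_j,\ldots,y_{j+\ell})$ for $0\le j\le\ell$. Then $\pi_j\mathcal L\subseteq\pi_0\mathcal L$. In any sublattice of $\mathcal L$ or of $\pi_0\mathcal L$ the integer vectors have index at most $q$, so the determinant is at least $b^{-n}$.

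Suppose $\Lambda$ minimises $\det\Lambda/\tau^{\rk\Lambda}$ among the sublattices of some $\Lambda_0\subseteq\mathcal L$. Then $\Lambda$ is primitive in $\Lambda_0$, and $\Lambda_0/\Lambda$ satisfies the determinant condition of Lemma~\ref{ball}. Every discrete image of $\Lambda$ under a linear map of norm at most $1$ has determinant at most $\tau^{\rk}$. Adding one summand at a time, we see that
\begin{equation}\label{dense}
\det\Gamma\le\tau^{\rk\Gamma}\quad\text{for every sum }\Gamma\text{ of lattices }\pi_j\Lambda.
\end{equation}

(a) Take $\Lambda_0=\mathcal L$ and $\tau=b^{\eta-1}$. Both $\Lambda$ and $\sum_{j\le\ell}\pi_j\Lambda$ have rank at most $n/(1-\eta)\le(1+2\eta)n$. The digits are linear in the $x_j$, so it suffices to show that the $x(s)$ lie in at most $e^{\eta n}$ cosets of $\Lambda$.

Let $A_i$ be the set of points of $\mathcal L/\Lambda$ of length at most $2^i\rho$, and put $I=\lfloor\log_2(b^\eta/M)\rfloor$. Lemma~\ref{ball} gives $|A_I|\le e^{O(N)}$. So for some $i<I$ we have $|A_i+A_i|\le|A_{i+1}|\le e^{O(N/I)}|A_i|$. By Theorem~\ref{pfr}, a proportion $e^{-O(N/I)}$ of $A_i$ lies in a translate of a sublattice of rank $O(N/I)$. Lemma~\ref{ball} for this sublattice gives $|A_0|\le|A_i|\le\exp(O(NI^{-1}\log I))$. This is at most $e^{\eta n}$ when $b$ is large.

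(b) Keep $\Lambda$ from (a). Let $\Lambda'$ be the minimiser inside $\Lambda$ for $\tau'=M\sqrt v/b$. Since $\rho\le\tau'\sqrt{2n}$, Lemma~\ref{ball} for $\Lambda/\Lambda'$ shows that the $x(s)$ lie in $e^{O(n)}$ cosets of $\Lambda'$, with an absolute constant. Each coset contains at most $(2M+1)^{\rk\Lambda'}$ of them, because their digit vectors lie in an affine space of dimension at most $\rk\Lambda'$. Hence $\rk\Lambda'\ge n/1500$. The cyclic group $\Lambda'/(\Lambda'\cap\Z^{N+1})$ therefore has order $q_*\ge1/\det\Lambda'\ge b^{n/3000}$, and $q_*\mid q$.

Let $R=\sum_{i\le r}R_iY^i$ be a primitive integer polynomial of least degree $r$ such that
\[
\sum_iR_iy_{j+i}=0,\qquad y\in\Lambda',\quad0\le j\le\ell.
\]
By the rank bound in (a), it exists and $r\le2n$. Since $y_i\equiv b^iy_0\bmod1$, we have $q_*\mid R(b)$.

By minimality of $r$, the vectors $(y_j,\ldots,y_{j+r-1})$ with $j\le\ell$ span $\R^r$. They arise by iterating a companion matrix, so those with $j\le r$ already span. Thus $\Gamma=\sum_{j\le r}\pi_j\Lambda'$ is a lattice of rank $r$ consisting of solutions of the recurrence $R$. By \eqref{dense}, $\det\Gamma\le(\tau')^r$.

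For any $k\ge r$, the integer solutions of length $k$ form a lattice of determinant at least $\mathcal M(R)^{k-r}$. Indeed, by Gauss's lemma its orthogonal lattice has the basis $Y^iR$, $0\le i<k-r$. Each basis vector has distance at least $\mathcal M(R)$ from the span of the earlier ones, since $\|PR\|_2\ge\mathcal M(R)$ for monic real $P$.

Applied to $\Gamma\cap\Z^{\ell+1}$, this gives $\mathcal M(R)^{\ell-2n}\le b^n$. So $\mathcal M(R)<b$ and $R(b)\ne0$. The map $y\mapsto(by_{j-1}-y_j)_j$ is therefore injective on $\R\Gamma$. It has norm at most $b+1$ and sends $\Gamma$ to integer solutions. Hence
\[
\mathcal M(R)^{\ell-2n}\le(2M\sqrt v)^{2n}.
\]
For large $v$, Lemma~\ref{mahler} leaves at most $e^{\eta n/2}$ possibilities for $R$. Let $\mathscr Q$ consist of the divisors of the corresponding numbers $R(b)$ that are at least $b^{n/3000}$.
\end{proof}

\subsection{Proof of Theorem~\ref{count}}
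The numbers whose digits equal $\min W$ from some place on give the lower bound. For the upper bound we may assume $W=\{0,\ldots,M-1\}$, since the other sets are rational affine images of this one. We take $M$ larger than an absolute constant, then $v$ even and large in terms of $M$, and then $b$ large in terms of $M$ and $v$. Put $N=vn$.

Let $X$ be the set of $s\in\Q/\Z$ within $b^{-N-2}$ of $K$ whose denominator is at most $b^n$ and \emph{coprime to $b$}. Then $X\subseteq\B(n,N,M)$, and the first $N$ digits of its elements lie in $W$. So a $b^{-k}$-separated subset of $X$ has at most $M^{k+1}$ elements. We shall prove
\begin{equation}\label{goal}
|X|\le M^ne^{o(n)}.
\end{equation}

This suffices. Indeed, put $k=n\lceil\log_2b\rceil$, and let $s$ be within $b^{-N-2-k}$ of $K$, with any denominator $q\le b^n$. There are $n^{O(1)}$ choices for $q'=\gcd(q,b^k)$. The point $b^ks$ is within $b^{-N-2}$ of $K$, and its denominator $q/q'$ is coprime to $b$. By \eqref{goal} with a smaller $n$, it takes at most $M^{n-\log_bq'}e^{o(n)}$ values. Each value determines $s$ modulo $(1/q')\Z$, so it comes from at most $M^{\log_bq'+1}$ points $s$.

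Put $a=1/30000$ and $\tilde\omega_j=\omega_j-(M-1)/2$. Call $s\in X$ \emph{nearly periodic} if, for some $1\le i<i'\le2n$ and some sign,
\begin{equation}\label{periodic}
\frac1{N/2+1}\sum_{J=0}^{N/2}(\tilde\omega_{J+i'}\pm\tilde\omega_{J+i})^2\le M^{2-3a}.
\end{equation}

\underline{Step 1}: \emph{There are at most $M^ne^{o(n)}$ nearly periodic points.}

Fix $i,i'$ and the sign, and put $c=b^{i'-1}\pm b^{i-1}$. Fix also $g=\gcd(c,\den s)$. There are $e^{o(n)}$ such choices. The point $y=cs$ has denominator at most $b^{n_1}$, where $n_1=\lceil n-\log_bg\rceil$. It determines $s$ modulo $(1/g)\Z$, hence up to $M^{\log_bg+1}$ possibilities. So it suffices to show that $y$ takes $O(M^{n_1})$ values, and we may assume $n_1$ is large.

By \eqref{periodic} there is $J\le N/2$ such that, among the first $2n_1$ digits of $b^Jy$, at most $4n_1M^{-a}$ differ by more than $M^{1-a}$ from a constant. The constant is $0$ or $M-1$, according to the sign. Fix $J$ as well, and choose a prime $p\in[3M^{1-a},6M^{1-a}]$. The exceptional digits and the residues modulo $p$ of the others determine $b^Jy$, and hence $y$. By Proposition~\ref{core} with $\epsilon=a/4$, the number of possibilities is at most
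\[
4^{n_1}(5M)^{4n_1M^{-a}}(2M)^{\epsilon n_1}p^{(1+\epsilon)n_1}\le M^{n_1}.
\]

Now suppose that, for arbitrarily large $n$, the set $X'$ of points of $X$ that are not nearly periodic has at least $M^n$ elements. We derive a contradiction, which proves \eqref{goal}. Put $\eta=M^{-1/2000}$.

\underline{Step 2}: \emph{At least $M^ne^{-\eta n}$ points of $X'$ have the same denominator.}

Apply Lemma~\ref{spread} to $X'$, with $t=\lfloor M^{1/1000}\rfloor$ and $b^\kappa=e^{1/t}$. Write $q_0=b^{n-n'}$ and $n^*=\lceil n-n'+tn'\rceil$. The random sum $S=s_1+\cdots+s_t$ lies in $\B(n^*,N,tM)$. As $n^*\le tn$ and $v$ is large, $N/n^*$ is as large as we need. Let $P$ be the largest probability of a value of $q_0s_1$. The fibres of $s\mapsto q_0s$ are $1/q_0$-separated, so
\[
P\le M^{n-n'+1}/|Y|\le M^{1-n'}e^{n/t}.
\]
On the event in Lemma~\ref{spread}(ii), each value of $S$ has probability at most $P^te^{o(n)}$.

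We claim that $tn'\le10^4n$. Otherwise $P^te^{o(n)}\le M^{-0.999n^*}$. By Proposition~\ref{denoms}, at most $(tM)^{0.996n^*}\le M^{0.998n^*}$ elements of $\B(n^*,N,tM)$ have a denominator shared by fewer than $(tM)^{n^*/1000}$ elements. So $S$ avoids them with probability $1-o(1)$. By Proposition~\ref{fixed}(b), $\den S$ then has a divisor $q_*\ge b^{n^*/3000}$ in a fixed set of at most $\exp(n^*/(10^4t))$ integers.

Fix $q_*$ in this set, and put $d=q_*/\gcd(q_*,q_0)\ge b^{n^*/5000}$. If $q_*\mid\den S$, then $d=d_1\cdots d_t$ with $d_i\mid\den(q_0s_i)$. By Lemma~\ref{spread}(i), this has probability at most $e^{o(n)}d^{-\kappa}\le\exp(o(n)-n^*/(5000t))$. The sum over $q_*$ is $o(1)$, a contradiction. This proves the claim.

Thus $S$ takes at most $(2tM+1)^{2n^*}=M^{O(n)}$ values, with an absolute constant. Hence $P\ge M^{-O(n/t)}$. So some fibre of $s\mapsto q_0s$ in $Y$ has $P|Y|\ge M^ne^{-\eta n}$ elements. They all have denominator $q_0\den(q_0s)$.

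\underline{Step 3}: \emph{One of these points is nearly periodic.}

All implied constants in this step are absolute. By Proposition~\ref{fixed}(a), at least $M^ne^{-2\eta n}$ of the points from Step~2 lie in one part. Choose $s$ uniformly among them, and choose $J$ independently and uniformly in $\{0,\ldots,N/2\}$. Put
\[
\xi=\frac{\sqrt{12}}M(\tilde\omega_{J+1},\ldots,\tilde\omega_{J+n}),\qquad\xi'=\frac{\sqrt{12}}M(\tilde\omega_{J+n+1},\ldots,\tilde\omega_{J+2n}).
\]
The common denominator is at most $b^n$ and coprime to $b$. So, given $J$, each of $\xi$ and $\xi'$ determines $s$, and has entropy at least $n\log M-2\eta n$.

By Marton's inequality \cite{marton}, a random word in $W^n$ of entropy $n\log M-\Delta$ can be coupled with a uniform word so that the expected number of differing letters is at most $\sqrt{n\Delta/2}$. We add uniform noise in $[-1/2,1/2]$ to the letters of the uniform words and rescale. This gives random vectors $U,U'$, each uniform on $[-\sqrt3,\sqrt3]^n$ given $J$, with
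\begin{equation}\label{coupling}
\mathbb E|\xi-U|^2+\mathbb E|\xi'-U'|^2=O(\eta^{1/2}n).
\end{equation}
The bound also holds given $J$, so the conditional mean of $(\xi,\xi')$ has squared length $O(\eta^{1/2}n)$. After subtracting this mean, $(\xi,\xi')$ lies in $V$. Hence $(U,U')$ has mean squared distance $O(\eta^{1/2}n)$ from $V$.

Let $A=\mathbb E(U'U^T)$, with singular values $\varsigma_i\le1$. The covariance matrix of $(U,U')$ has eigenvalues $1\pm\varsigma_i$. Its $2n-\dim V\ge(1-2\eta)n$ smallest eigenvalues have sum $O(\eta^{1/2}n)$. Therefore
\[
\mathbb E|U'-AU|^2=\sum_i(1-\varsigma_i^2)=O(\eta^{1/2}n).
\]
So at least $3n/4$ rows $A_j$ satisfy $\mathbb E(U_j'-A_j\cdot U)^2=1-|A_j|^2=O(\eta^{1/2})$. For such a row, $U'_j$ and $A_j\cdot U$ have bounded sixth moments, so their fourth moments
\[
\frac95\qquad\text{and}\qquad3|A_j|^4-\frac65\sum_iA_{ji}^4
\]
differ by $O(\eta^{1/4})$. It follows that $|A_{ji}|=1-O(\eta^{1/4})$ for some $i$.

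Since $A$ has norm at most $1$, different rows give different $i$. By \eqref{coupling}, we can therefore choose such a pair $(i,j)$ with $\mathbb E(\xi_i-U_i)^2$ and $\mathbb E(\xi_j'-U_j')^2$ both $O(\eta^{1/2})$. For a suitable sign, we obtain
\[
\mathbb E(\tilde\omega_{J+n+j}\pm\tilde\omega_{J+i})^2=O(\eta^{1/4}M^2)=O(M^{2-1/8000}).
\]
Since $3a<1/8000$ and $M$ is large, some $s\in X'$ satisfies \eqref{periodic}. This contradiction proves \eqref{goal}, and with it Theorems~\ref{count} and~\ref{A}. \qed

\section{Proof of the generalisation in \S~\ref{gen}}

\begin{proof}[Proof of Theorem~\ref{general}]
We may assume $\epsilon\le1$. Apply Proposition~\ref{core} with $\epsilon^2/2$. A rational of denominator at most $b^n$ within $b^{-vn-2}$ of $K=C_{b,W}$ lies in $\B(n,vn,M)$. Its first $4n$ digits belong to $W$ and determine it. So for large $n$ the number of such rationals is at most
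\[
M^{\epsilon^2n/2}|W|^{(1+\epsilon^2/2)n}\le|W|^{(1+\epsilon)n}.
\]
Hence $N_K(Q,v+1)\ll Q^{(1+\epsilon)\delta}$, and Proposition~\ref{reduce} applies with $\lambda_0=v+1$.
\end{proof}

\end{document}
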